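\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\D}{\mathbb D}
\newcommand{\cV}{\mathcal V}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\Nm}{\mathrm N}\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
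\title{Non-split sums of multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $-d$ be a non-square and let $f,g$ be multiplicative functions bounded by one. We sum $f(a)g(c)$ over the solutions of $ac=n^2+d$ with $a,n,c$ of size $X$. We prove that there is cancellation unless both functions imitate twisted Dirichlet characters at the primes that split in $\Q(\sqrt{-d})$. This is the non-split counterpart of the two-point Chowla and Elliott conjectures. It holds at every scale, with no average over $d$. In particular the Liouville function cancels along $n^2+d$ when $n$ is weighted by the number of divisors of $n^2+d$ in $(n/2,n]$. We also show that the two factors obey independent Dickman laws.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Few multiplicative functions can be averaged over the values of an irreducible quadratic polynomial. Fix an integer $d$ such that $-d$ is not a square, and consider
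\begin{equation}\label{aim}
\sum_{n\le X}g(n^2+d).
\end{equation}
Templier and Tsimerman \cite{TT} call these sums \emph{non-split}, since a split polynomial such as $n^2-1$ leads to the correlation $\sum g(n-1)g(n+1)$. They estimate smoothed versions of \eqref{aim} with a power saving when $g$ is the coefficient sequence of a cusp form on $\mathrm{GL}_2$. In the split case there is now a theory for all bounded multiplicative functions, including the Liouville function $\lambda$ \cite{Tao,O1}. The purpose of this article is to give such a theory in the non-split case.

The number $n^2-1$ comes with a factorization into two integers of the same size. The number $n^2+d$ does not, so we sum over all such factorizations that happen to exist. Let $\cV_d$ be the set of triples $(a,n,c)$ of positive integers with
\[
ac=n^2+d.
\]
For a continuous function $W$ of compact support in $(0,\infty)^2$ one has
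\begin{equation}\label{count}
\sum_{\cV_d}W\Bigl(\frac aX,\frac nX\Bigr)=\kappa_dI(W)X+o(X),\qquad I(W)=\iint W(x,y)\frac{dx\,dy}x,
\end{equation}
with $\kappa_d>0$, see \S\ref{roots}. Let $K=\Q(\sqrt{-d})$, let $\cP$ be the set of primes that split in $K$, and put
\[
\D(f,g)^2=\sum_{p\in\cP}\frac{1-\Re f(p)\overline{g(p)}}p .
\]

\begin{theorem}\label{main}
Let $f$ and $g$ be multiplicative functions with $|f|,|g|\le1$. Assume that
\begin{equation}\label{np}
\D(g,\psi n^{it})=\infty\quad\text{for all Dirichlet characters $\psi$ and all $t\in\R$.}
\end{equation}
Then for every $W$ as above and every periodic function $\Theta$ on $\Z^3$,
\[
\sum_{(a,n,c)\in\cV_d}f(a)g(c)\,\Theta(a,n,c)\,W\Bigl(\frac aX,\frac nX\Bigr)=o(X)\qquad(X\to\infty).
\]
\end{theorem}

\begin{remarks}
\begin{enumerate}[(i)]
\item By symmetry the hypothesis may be put on $f$ instead. It cannot be dropped, as twisted characters show.
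\item Condition \eqref{np} is the one in Elliott's original conjecture, restricted to $\cP$. In the split case that condition is insufficient and has to be made uniform in $t$ \cite{MRT}. Here no correction is needed.
\item The theorem holds for any irreducible quadratic polynomial with positive leading coefficient in place of $n^2+d$, see \S\ref{deduce}.
\end{enumerate}
\end{remarks}

Let $\Delta(n)$ be the number of divisors of $n^2+d$ in $(n/2,n]$. Its mean value is $\kappa_d\log2$. Here and below we omit the finitely many $n$ with $n^2+d<0$.

\begin{corollary}\label{chowla}
Let $g$ be completely multiplicative with $|g|\le1$, and assume \eqref{np}. Then
\[
\sum_{n\le X}g(n^2+d)\Delta(n)=o(X).
\]
In particular $\sum_{n\le X}\lambda(n^2+d)\Delta(n)=o(X)$.
\end{corollary}

\begin{remarks}
\begin{enumerate}[(i)]
\item In this generality the statement is false without the weight (compare \cite{Kl}). By Chebyshev's argument, $\gg X$ of the numbers $n^2+d$ with $n\le X$ have a prime factor above $2X$. Each such prime divides only one of them, and the sum of the reciprocals of these primes is $o(1)$. Changing $\lambda$ at these primes, for a sparse sequence of $X$, preserves \eqref{np} and destroys the cancellation in \eqref{aim}.
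\item Chowla's conjecture that $\sum_{n\le X}\lambda(n^2+d)=o(X)$ is not proved here. Unlike \cite{TT}, we obtain no rate and no uniformity in $d$.
\end{enumerate}
\end{remarks}

\subsection{Applications}
When $d=1$ the weight disappears if lattice points are listed by their argument. The result is then a statement about consecutive terms, as in the split case.

\begin{corollary}\label{gauss}
Let $v_1,\dots,v_M$ be the primitive vectors of $\Z^2$ with $|v|^2\le X$, ordered by argument. Let $f,g$ be as in Theorem~\ref{main}, with $K=\Q(i)$. Then $\sum_{k<M}f(|v_k|^2)g(|v_{k+1}|^2)=o(M)$.
\end{corollary}

The method also reaches the large prime factors. Let $P^+(m)$ be the largest prime factor of $m$, and let $\rho$ be Dickman's function.

\begin{theorem}\label{dickman}
For fixed $u,u'\ge1$,
\[
\sum_{\substack{(a,n,c)\in\cV_d\\ P^+(a)\le X^{1/u},\ P^+(c)\le X^{1/u'}}}W\Bigl(\frac aX,\frac nX\Bigr)=\rho(u)\rho(u')\kappa_dI(W)X+o(X).
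\]
In particular, for every $\epsilon>0$ and all large $X$, there are $\gg_{d,\epsilon}X/(\log X)^3$ integers $n\le X$ with $P^+(n^2+d)\le X^\epsilon$.
\end{theorem}

\subsection{Previous works}
Power savings in \eqref{aim} are due to Hooley \cite{Ho} for the divisor function, and to Blomer \cite{Bl}, Templier \cite{Te} and Templier--Tsimerman \cite{TT} for cusp forms. These arguments use the identity $\tau=1*1$ or automorphy.

Sign changes of $\lambda$ along polynomials are studied in \cite{Ter}. Cancellation along irreducible quadratics has been available only on average over the polynomial. Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} obtain it for the unweighted sums $\sum_{n\le X}\mu(n^2+h)$ for almost all $h\le X^{1-o(1)}$.

A positive proportion of the numbers $n^2+1$ are $n^{4/5+\epsilon}$-smooth \cite{Ha}, see also \cite{Da}. For arbitrarily small exponents, Bober, Fretwell, Martin and Wooley \cite{BFMW} find infinitely many smooth values of every quadratic, along very sparse polynomial subsequences.

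In the split case, Tao \cite{Tao} proved the two-point Elliott conjecture for logarithmic averages, and Helfgott and Radziwi\l\l\ \cite{HR} introduced a second approach through expander graphs. Ordinary averages and the joint Dickman law are treated in the recent preprints \cite{O1,O2}.

\subsection{Methods of proof}
Suppose first that $a$ has size $X/T$, where $T$ is a large constant. Each root of $n^2+d$ modulo $a$ then gives about $T$ values of $n$. Cauchy--Schwarz removes $f(a)$ and leaves $g(c)\overline{g(c')}$, where $ac=n^2+d$ and $ac'=(n+ja)^2+d$. With $m=c+jn$ one has
\begin{equation}\label{compose}
cc'=m^2+j^2d,\qquad c\equiv m\pmod j .
\end{equation}
Without the congruence, the union of these quadrics over $j\ll T$ describes all pairs of lattice points in $K$ with nearly the same argument. That sum is small, by a theorem of Matom\"aki--Radziwi\l\l\ type for narrow sectors. Its proof follows \cite{MR}. For related work on Gaussian integers see \cite{JT,Ku}.

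So we must unbalance $a$ and $c$, and we must remove the congruence in \eqref{compose}. One device does both. Moving a prime from one factor to the other keeps us on the quadric and multiplies the summand by a known number. At a typical point of the quadric, $ac$ has about $2\log\log Z$ prime factors below $Z$. This allows about $(\log Z)^{\log4}$ moves, which change $\log a$ by $O(\log Z)$. Since $\log4>1$, the moves mix both the size and the residue class of $a$.

The mean square argument behind this count is that of Maier and Tenenbaum \cite{MT}. The idea of using Cauchy--Schwarz and small prime factors to replace one shift by an average over shifts is inspired by the recent work on the split case, in particular \cite{O2}. No result of \cite{O1,O2} is used.

\subsection{Structure of the article}
Section~\ref{bg} collects background and states the estimate for narrow sectors. Section~\ref{exchange} treats the exchange of prime factors. The results above are proved in Section~\ref{pf}, and the estimate for sectors in Section~\ref{sectors}.

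\section{Background on quadratic congruences and multiplicative functions}\label{bg}

\subsection{Roots of quadratic congruences}\label{roots}
Let $\chi_K$ be the quadratic character of $K$. Let $R(k)$ be the number of $\nu\bmod k$ with $\nu^2+d\equiv0$. This function is multiplicative and bounded on prime powers, and $R(p^e)=1+\chi_K(p)$ for $p\nmid2d$. Comparison with $\zeta_K$ gives $\sum_{k\le x}R(k)\sim\kappa_dx$ with $\kappa_d>0$. For fixed $m\ge1$ and $h\ne0$ one has
\[
\sum_{\substack{k\le x\\ m\mid k}}\ \sum_{\nu^2+d\equiv0\ (k)}e\Bigl(\frac{h\nu}k\Bigr)=o(x).
\]
This is known with a power saving: see \cite{Ho} for $m=1$, and \cite{DFI,To} in general. By Poisson summation in $n$ and partial summation, it follows that for fixed $m_1,m_2$,
\begin{equation}\label{hooley}
\sum_{\substack{m_1\mid a\\ am_2\mid n^2+d}}W\Bigl(\frac aX,\frac nX\Bigr)=X\sum_{m_1\mid a}\frac{R(am_2)}{am_2}\int W\Bigl(\frac aX,y\Bigr)dy+o(X).
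\end{equation}
This holds first for smooth $W$, and then for continuous $W$ by approximation. The case $m_1=m_2=1$ gives \eqref{count}.

\begin{lemma}\label{local}
Let $\cQ\subset\cP$ be a finite set of primes not dividing $2d$, and let $r$ be a product of distinct primes of $\cQ$. Restrict the sum in \eqref{count} to the triples for which $a$ has no prime factor in $\cQ$ and the $\cQ$-part of $n^2+d$ is $r$. Then the main term is multiplied by
\[
\delta(r)=\prod_{p\in\cQ}\frac{p-1}{p+1}\ \prod_{p\mid r}\Bigl(\frac2p-\frac2{p^2}\Bigr)\prod_{p\in\cQ,\,p\nmid r}\Bigl(1-\frac2p\Bigr).
\]
\end{lemma}

\begin{proof}
Detect both conditions by inclusion-exclusion and apply \eqref{hooley}. The first product is the effect on $\kappa_d$ of removing the Euler factors at $\cQ$. The other two make up the density of the $n$ for which the $\cQ$-part is $r$.
\end{proof}

\subsection{Multiplicative functions}

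\begin{lemma}\label{unique}
Let $|f|,|g|\le1$. All pairs $(\psi,t)$ with $\D(f\psi n^{it},g)<\infty$ have the same $t$, and their characters $\psi$ are induced by at most two primitive characters.
\end{lemma}

\begin{proof}
For two such pairs the triangle inequality gives $\D(\psi\overline{\psi'}n^{i(t-t')},1)<\infty$. So $L(s,\psi\overline{\psi'})L(s,\psi\overline{\psi'}\chi_K)$ has a pole at $1-i(t-t')$.
\end{proof}

Let $b$ be multiplicative, with $|b(p^e)|\le2$ for $p\in\cP$ and $b(p^e)=0$ for $p\notin\cP$. By \cite[Theorem 01]{HT}, uniformly in $b$,
\begin{equation}\label{HT}
\sum_{m\le y}|b(m)|\ll y\exp\Bigl(-\sum_{p\in\cP,\ p\le y}\frac{2-|b(p)|}p\Bigr).
\end{equation}
Hal\'asz's theorem, in the comparative form of \cite{IKW}, gives
\begin{equation}\label{halasz}
\sum_{m\le y}b(m)=o(y)\quad\text{if}\quad\sum_{p\in\cP}\frac{2-\Re b(p)p^{-it}}p=\infty\ \text{ for all }t\in\R.
\end{equation}

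\subsection{Lattices and narrow sectors}\label{lattices}
A \emph{lattice} is an oriented free $\Z$-module $L$ of rank two with an integral symmetric bilinear form $\langle\,,\rangle$ of Gram determinant $d$. When $d>0$ we require it to be positive definite. There are finitely many lattices up to isomorphism. Put $Q(v)=\langle v,v\rangle$, and write $v\wedge v'\in\Z$ for the determinant in an oriented basis.

Fix a connected component $C$ of $\{Q>0\}$ in $L\otimes\R$. If $d>0$ there is an angle $\vartheta:C\to\R/2\pi\Z$ such that
\begin{equation}\label{angle}
\bigl(\langle v,v'\rangle,\ |d|^{1/2}\,v\wedge v'\bigr)=\sqrt{Q(v)Q(v')}\,(\cos\alpha,\sin\alpha),\qquad\alpha=\vartheta(v')-\vartheta(v).
\end{equation}
If $d<0$ the same holds with $\vartheta:C\to\R$ and hyperbolic functions. It follows that the primitive vectors of $C$ with $Q(v)\ll Y$ have angles spaced by $\gg1/Y$. The oriented automorphisms of $L$ act freely on $\{Q>0\}$. A fundamental domain is given by $v\in C$ and $\vartheta(v)\in I_L$, for a bounded interval $I_L$.

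Fix a coset $\Lambda$ of a sublattice of finite index in $L$, and a function $U\in C_c^\infty(0,\infty)$. For a function $G$ on the positive integers, put
\[
\cA(\theta)=\frac1H\sum_{\substack{v\in\Lambda\cap C\text{ primitive in }L\\ \theta<\vartheta(v)\le\theta+H/Y}}G(Q(v))\,U\Bigl(\frac{Q(v)}Y\Bigr).
\]

\begin{proposition}\label{sector}
Let $G$ be one of the following:
\begin{enumerate}[(a)]
\item a multiplicative function $g$ with $|g|\le1$ that satisfies \eqref{np};
\item the function $G(m)=1_{P^+(m)\le X^{1/u}}-\rho(u)$, with $u\ge1$ fixed.
\end{enumerate}
Put $Y=TX$ and $H=\sqrt T$. Then for every bounded interval $I$,
\[
\lim_{T\to\infty}\limsup_{X\to\infty}\int_I|\cA(\theta)|\,d\theta=0 .
\]
\end{proposition}

The proof is given in Section~\ref{sectors}.

\section{Exchanging prime factors}\label{exchange}

\subsection{Statement}
Let $F=F_X$ be functions on the positive integers with $|F|\le1$. We say that $F$ has \emph{type} $f$, where $|f|\le1$, if for all but finitely many primes $p$ one has $F(pm)=f(p)F(m)$ whenever $p\nmid m$ and $X$ is large in terms of $p$. A multiplicative function bounded by one is its own type, and the function in Proposition~\ref{sector}(b) has type $1$. We write $\widehat w(t)=\int w(y)e^{-ity}dy$.

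\begin{proposition}\label{move}
Let $F$ and $G$ have types $f$ and $g$. Let $\Theta$ have period $q$, and let $w\in C_c(\R)$ and $V\in C_c(0,\infty)$. Assume that $\widehat w(t)=0$ whenever $\D(f\psi n^{it},g)<\infty$ for some character $\psi\bmod q$. Then
\[
\sum_n\Bigl|V\Bigl(\frac nX\Bigr)\sum_{ac=n^2+d}F(a)G(c)\,\Theta(a,n,c)\,w\Bigl(\log\frac aX\Bigr)\Bigr|=o(X).
\]
\end{proposition}

\subsection{A random convolution}
Let $\cN$ be a random set of primes of $\cP$ exceeding $z$. Each $p$ is included independently, with probability $\pi_p=4/p+O(p^{-2})$. Let $h$ be completely multiplicative with $|h|=1$, and put
\[
(M_pw)(y)=\tfrac12\bigl(w(y)+h(p)w(y+\log p)\bigr).
\]
These operators are commuting contractions of $L^1(\R)$. We write $M_p^0$ when $h=1$.

\begin{lemma}\label{random}
Let $w\in C_c(\R)$. Assume that $\widehat w(t)=0$ whenever $\D(hn^{it},1)<\infty$. Then almost surely $\|\prod_{p\in\cN,\,p\le Z}M_pw\|_1\to0$ as $Z\to\infty$.
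\end{lemma}

\begin{proof}
\emph{Step 1: the untwisted case.} We claim that almost surely
\begin{equation}\label{flat}
\Bigl\|\prod_{p\in\cN\cap(z',Z]}M^0_pv\Bigr\|_1\to0\quad\text{for all $z'$ and all $v\in L^1$ with }\int v=0 .
\end{equation}
By separability we may fix $z'$ and take $v\in C_c^\infty$. Let $v_Z$ be the function in \eqref{flat}, and let $\omega=|\cN\cap(z',Z]|$. Then
\[
2^\omega|\widehat{v_Z}(t)|^2=|\widehat v(t)|^2\prod_{p\in\cN\cap(z',Z]}\bigl(1+\cos(t\log p)\bigr).
\]
The expectation of the product is
\[
\prod_{p\in\cP\cap(z',Z]}\bigl(1+\pi_p\cos(t\log p)\bigr)\ll\Bigl|\zeta_K\Bigl(1+\frac1{\log Z}+it\Bigr)\Bigr|^2\ll t^{-2}+t^2 .
\]
As $\widehat v(0)=0$, we get $\E\bigl(2^\omega\|v_Z\|_2^2\bigr)\ll1$.

The support of $v_Z$ lies in an interval of length $O(1)+\sum_{p\in\cN,\,p\le Z}\log p$, whose expectation is $O(\log Z)$. Also $\omega\sim2\log\log Z$ in probability, because $\cP$ has density $1/2$. By Cauchy--Schwarz, $\|v_Z\|_1^2\le(\log Z)^{1-\log4+o(1)}$ with probability $1-o(1)$. Since $\|v_Z\|_1$ is non-increasing in $Z$, this proves \eqref{flat}.

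\emph{Step 2: the obstruction is a character.} Fix an infinite set $\cN=\{p_1<p_2<\cdots\}$ that satisfies \eqref{flat}. Suppose that $\|M_{p_1}\cdots M_{p_m}w\|_1\ge\delta>0$ for all $m$. We show that there is $t\in\R$ with $\widehat w(t)\ne0$ and
\begin{equation}\label{conv}
\sum_{p\in\cN}\bigl(1-\Re h(p)p^{it}\bigr)<\infty .
\end{equation}

Choose a smooth compactly supported probability density $\beta$ with $\|w*\beta-w\|_1<\delta/2$. Apply duality to $M_{p_1}\cdots M_{p_m}(w*\beta)$ and move $\beta$ to the other side. This gives uniformly Lipschitz functions $\phi_{m,m}$, bounded by $1$, with $|\int\phi_{m,m}M_{p_1}\cdots M_{p_m}w|\ge\delta/2$. Apply the transposes of $M_{p_m},\dots,M_{p_1}$ in turn, and let $m\to\infty$ along a subsequence given by Arzel\`a--Ascoli. We obtain uniformly Lipschitz functions $\phi_k$ with $|\phi_k|\le1$ and
\begin{equation}\label{harm}
\phi_{k-1}(y)=\tfrac12\bigl(\phi_k(y)+h(p_k)\phi_k(y-\log p_k)\bigr),\qquad\int\phi_0w\ne0 .
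\end{equation}

Let $\varepsilon_1,\varepsilon_2,\dots$ be independent fair bits, and put $s_k=\prod_{l\le k}p_l^{\varepsilon_l}$. In this step expectations refer to these bits. By \eqref{harm}, $h(s_k)\phi_k(y-\log s_k)$ is a bounded martingale. Almost surely it converges for all $y$ to a Lipschitz function $\cM(y)$.

Fix $u\in\R$ and put $\Psi_m(y)=\phi_m(y+u)\overline{\phi_m(y)}$. The conditional expectation of $\cM(y+u)\overline{\cM(y)}$, given the first $k$ bits, is $\Psi^{(k)}(y-\log s_k)$, where
\[
\Psi^{(k)}(y)=\lim_{m\to\infty}\E\,\Psi_m\bigl(y-\log(s_m/s_k)\bigr).
\]
If $\int v=0$, then $\int\Psi^{(k)}v=\lim_m\int\Psi_m\,M^0_{p_{k+1}}\cdots M^0_{p_m}v=0$ by \eqref{flat}. So the continuous function $\Psi^{(k)}$ is constant, for every $k$. Hence, almost surely, $\cM(y+u)\overline{\cM(y)}=\Gamma(u)$ for all $y$ and $u$, with $\Gamma$ deterministic.

We have $\Gamma(0)>0$, since $\phi_0=\E\cM$ is not zero. Thus $\cM(y+u)=\cM(y)\Gamma(u)/\Gamma(0)$, and so $\Gamma(u)/\Gamma(0)=e^{-itu}$ for some real $t$. Taking conditional expectations gives $\phi_k(y)=c_ke^{-ity}$ with $|c_k|\le1$. Now \eqref{harm} says that $c_0\widehat w(t)\ne0$ and $c_0=c_k\prod_{l\le k}\frac12(1+h(p_l)p_l^{it})$. This implies \eqref{conv}.

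\emph{Step 3: the character is not random.} Under \eqref{flat}, at most one $t$ satisfies \eqref{conv}. Indeed two values $t\ne t'$ would give $\prod_{p\in\cN,\,p>z'}|\frac12(1+p^{i(t-t')})|>0$ for large $z'$. This contradicts \eqref{flat} for any $v$ with $\widehat v(0)=0$ and $\widehat v(t-t')\ne0$.

For a compact interval $J$, consider the event that \eqref{conv} holds for some $t\in J$. It is measurable, since it says that the minima over $J$ of the partial sums are bounded. It is a tail event, so its probability is $0$ or $1$.

Suppose that the conclusion of the lemma fails with positive probability. By Step 2, some $J$ gives probability $1$. By repeated bisection and uniqueness, there is a fixed $t_0$ for which \eqref{conv} holds almost surely, and $\widehat w(t_0)\ne0$. The terms of \eqref{conv} are independent, bounded and non-negative, so the sum of their expectations converges. Thus $\D(hn^{it_0},1)<\infty$, against the hypothesis.
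\end{proof}

\subsection{Proof of Proposition~\ref{move}}
Assume $|\Theta|\le1$. Let $z$ exceed $q$, $2|d|$ and the exceptional primes of $F$ and $G$. Put $\cQ=\cP\cap(z,Z]$. We let $X$, then $Z$, then $z$ tend to infinity.

Consider the $n$ for which the $\cQ$-part $r$ of $n^2+d$ is squarefree. Each factorization is uniquely of the form $a=a_0s$, $c=c_0r/s$ with $s\mid r$ and $a_0c_0r=n^2+d$. Extending $f$ and $g$ multiplicatively from the primes, we have
\[
F(a)G(c)=F(a_0)G(c_0)f(s)g(r/s).
\]
For fixed $n$ and $a_0$, the value $\Theta(a_0s,n,c_0r/s)$ depends only on the invertible class $s\bmod q$. So it is a combination of the characters $\psi(s)$ modulo $q$, with coefficients bounded by $1$. Put
\[
w_{r,\psi}(y)=\frac1{\tau(r)}\sum_{s\mid r}f(s)\psi(s)g(r/s)\,w(y+\log s).
\]
Take absolute values outside the sum over $s$, and apply Lemma~\ref{local} to the pairs $(a_0,n)$. These $n$ contribute at most
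\begin{equation}\label{exp}
\kappa_d\|V\|_1X\sum_{\psi\bmod q}\sum_r\tau(r)\delta(r)\|w_{r,\psi}\|_1+o(X).
\end{equation}

The weights $\tau(r)\delta(r)$ form a product measure of total mass
\[
\prod_{p\in\cQ}\frac{p-1}{p+1}\Bigl(1+\frac2p-\frac4{p^2}\Bigr)=1+O(1/z).
\]
The same computation with $|w|$ and $F=G=\Theta=1$ is an asymptotic equality. Subtracting it from \eqref{count} shows that the remaining $n$ contribute $O(X/z)+o(X)$.

After normalization, the measure includes each $p$ in $r$ with probability $4/p+O(p^{-2})$. It remains to show that $\E\|w_{r,\psi}\|_1\to0$ for each $\psi$. If $\sum_{p\in\cP}(2-|f(p)|-|g(p)|)/p$ diverges, this follows from
\[
\|w_{r,\psi}\|_1\le\|w\|_1\prod_{p\mid r}\frac{|f(p)|+|g(p)|}2 .
\]
If it converges, replace $f(p)$ and $g(p)$ by nearest points of the unit circle. This changes the expectation by at most a constant times the tail of the series beyond $z$. It does not affect the finiteness of $\D(f\psi n^{it},g)$. Now apply Lemma~\ref{random} with $h=f\psi\bar g$, and dominated convergence. \qed

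\section{Proof of Theorems~\ref{main} and~\ref{dickman}}\label{pf}

We prove the following statement. Let $F$ have type $f$, and let $G$, of type $g$, be as in Proposition~\ref{sector}. Then
\begin{equation}\label{goal}
S:=\sum_{\cV_d}F(a)G(c)\,\Theta(a,n,c)\,W\Bigl(\frac aX,\frac nX\Bigr)=o(X).
\end{equation}
We assume that $|\Theta|\le1$ and that $\Theta$ has period $q$. By \eqref{count} and uniform approximation we may take $W(x,y)=w(\log x)V(y)$, with $w$ and $V$ smooth. Terms $o(\cdot)$ refer to $X\to\infty$ with all other parameters fixed. Until \S\ref{end}, constants in $O(\cdot)$ depend only on $d$, $w$ and $V$.

\subsection{Passing to an unbalanced sum}
For $T\ge1$, let $S(T)$ be the sum $S$ with $w(\log(aT/X))$ in place of $w(\log(a/X))$. By Lemma~\ref{unique} there is $t_0$ such that $\D(f\psi n^{it},g)<\infty$ forces $t=t_0$. The Fourier transform of $w(y)-T^{-it_0}w(y+\log T)$ vanishes at $t_0$. So Proposition~\ref{move} gives
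\begin{equation}\label{unbal}
S=T^{-it_0}S(T)+o(X).
\end{equation}

\subsection{Cauchy--Schwarz}
In $S(T)$ there are $O(X/T)$ pairs $(a,\,n\bmod a)$. Hence
\begin{equation}\label{cs}
|S(T)|^2\ll\frac XT\sum_{j\in\Z}S_j,
\end{equation}
where, with $n'=n+ja$ and $c'=c+2jn+j^2a$,
\[
S_j=\sum_{\cV_d}G(c)\overline{G(c')}\,\Theta(a,n,c)\overline{\Theta(a,n',c')}\,\Bigl|w\Bigl(\log\frac{aT}X\Bigr)\Bigr|^2V\Bigl(\frac nX\Bigr)\overline{V\Bigl(\frac{n'}X\Bigr)}.
\]
We have $S_j\ll X$ and $S_{-j}=\overline{S_j}$, and $S_j=0$ unless $j\ll T$.

Let $\epsilon>0$. Choose $z$ larger than $1/\epsilon$, $q$ and $2|d|$. Take it also larger than the conductor of every character $\psi$ such that $\D(g\psi n^{it},\bar g)<\infty$ for some $t$. This is possible by Lemma~\ref{unique}.

Write $j=j_0j_1$, where $j_0$ is composed of the primes $p\le z$ and $j_1$ of the others. Choose $B$ so that the sum of $1/j_0$ over all such $j_0>B$ is at most $\epsilon$. Let $\eta:\R\to[0,1]$ be smooth, equal to $0$ below $\epsilon/2$ and to $1$ above $\epsilon$. For $T\ge1/\epsilon$,
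\begin{equation}\label{sigma}
\sum_jS_j=2\Re\Sigma+O(\epsilon TX),\qquad\Sigma=\sum_{j>0,\ j_0\le B}\eta(j/T)S_j .
\end{equation}

\subsection{Removing the congruence}
Fix $j>0$ and put $m=c+jn$. Then $(c,m,c')\in\cV_{j^2d}$. Conversely, a point of $\cV_{j^2d}$ gives a rational solution of $ac=n^2+d$ through
\begin{equation}\label{inverse}
n=\frac{m-c}j,\qquad a=\frac{c+c'-2m}{j^2}.
\end{equation}

Put $Y=TX$, $x=\sqrt{c/Y}$, $x'=\sqrt{c'/Y}$ and $s=j/T$. In the relevant range $m=Yxx'+o(1)$. So the smooth weight in $S_j$ equals $\Omega(x,x',s)+o(1)$, where
\[
\Omega(x,x',s)=\Bigl|w\Bigl(\log\frac{(x'-x)^2}{s^2}\Bigr)\Bigr|^2\,V\Bigl(\frac{x(x'-x)}s\Bigr)\overline{V\Bigl(\frac{x'(x'-x)}s\Bigr)} .
\]
On the support of $\Omega$, the variables $x,x'$ lie in a compact subset of $(0,\infty)$ and $s$ is bounded.

Define $\Theta_j(c,m,c')=\Theta(a,n,c)\overline{\Theta(a,n',c')}$ if the numbers \eqref{inverse} are integral at all $p\le z$, and $\Theta_j=0$ otherwise. This makes sense because $z>q$, and $\Theta_j$ has period $qj_0^2$.

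By \eqref{hooley}, the terms of $S_j$ with $p\mid c$ contribute $O(X/p)+o(X)$ for each $p\mid j_1$. The other terms have $(m,j_1)=1$. Conversely, let $(c,m,c')\in\cV_{j^2d}$ with $(m,j_1)=1$. Then $(c,j_1)=1$, and $ac=n^2+d$ shows that $a$ and $n$ are integral at all $p\mid j_1$ if and only if $c\equiv m\pmod{j_1}$. Therefore
\[
S_j=\frac1{\varphi(j_1)}\sum_{\psi\bmod j_1}S_j(\psi)+O\Bigl(X\sum_{p\mid j_1}\frac1p\Bigr)+o(X),
\]
where
\[
S_j(\psi)=\sum_{\cV_{j^2d}}\overline{\psi(m)}\,\psi(c)G(c)\,\overline{G(c')}\,\Theta_j(c,m,c')\,\Omega(x,x',s).
\]

Let $\psi$ be non-principal. We apply Proposition~\ref{move} to $j^2d$, which defines the same field $K$, and to the functions $\psi G$ and $\overline G$. For every $\psi_0\bmod qj_0^2$ the conductor of $\psi\psi_0$ exceeds $z$. So $\D(g\psi\psi_0n^{it},\bar g)=\infty$ for all $t$, and the hypothesis of the proposition holds for every test function. Approximating $\Omega$ by sums of products of a function of $c/X$ and a function of $m/X$, we get $S_j(\psi)=o(X)$.

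Let $S_j^\circ$ be the term of the principal character. Since $\sum_{j\ll T}\sum_{p\mid j_1}1/p\ll T/z$, we obtain
\begin{equation}\label{principal}
\Sigma=\sum_{j>0,\ j_0\le B}\frac{\eta(j/T)}{\varphi(j_1)}S_j^\circ+O(\epsilon TX)+o(X).
\end{equation}

\subsection{Pairs of lattice vectors}
Let $(c,m,c')\in\cV_{j^2d}$ with $(m,j_1)=1$. Give $\Q v\oplus\Q v'$ the form with $Q(v)=c$, $\langle v,v'\rangle=m$ and $Q(v')=c'$. We look for a lattice $L$ containing $v$ and $v'$, with
\begin{equation}\label{pair}
v\wedge v'=j,\qquad v'\equiv v\pmod{j_0L}.
\end{equation}
This is a local question.
\begin{itemize}
\item At $p\le z$, the module $L_p$ must have the basis $v$, $e=(v'-v)/j$. Here $Q(e)=a$ and $\langle e,v\rangle=n$. So $L_p$ is integral exactly when $a,n\in\Z_p$.
\item At $p\mid j_1$, the number $c$ is a unit, so $\Z_pv$ is an orthogonal summand. Then $L_p$ must have the basis $v$, $(v'-mv/c)/j$. The form has values $c$ and $d/c$ on this basis, so it is integral.
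\item At the other primes, $v$ and $v'$ are a basis.
\end{itemize}
In each case $v$ and $v'$ are primitive. So $S_j^\circ$ is a sum over the isomorphism classes of triples $(L,v,v')$ such that $v,v'$ are primitive, $\langle v,v'\rangle>0$, \eqref{pair} holds, and $(Q(v)Q(v'),j_1)=1$. We combine the last condition with $1/\varphi(j_1)$ into the weight
\[
\frac{j_0}j\prod_{p\mid j,\ p>z}\sigma_p,\qquad\sigma_p=\frac p{p-1}\,1_{p\nmid Q(v)Q(v')}.
\]

Next we truncate this product. The classes $(L,v)$ with $v$ primitive and $Q(v)=c$ number $R(c)$. Given $j$, the vector $v'$ is determined modulo $\Z v$, which leaves $O(1)$ choices with $Q(v),Q(v')\asymp Y$. So for each $j$ there are $O(Y)$ triples, and $O(Y/p)$ of them have $p\mid Q(v)Q(v')$. Omitting the factors $\sigma_p$ with $p>z'$ therefore changes \eqref{principal} by
\[
\ll\frac{BY}{\epsilon T}\sum_{j\ll T}\frac j{\varphi(j)}\sum_{p\mid j,\ p>z'}\frac1p\ll\frac{BTX}{\epsilon z'} .
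\]
We take $z'=z+B/\epsilon^2$.

Now regard $j=v\wedge v'$ as a function of the pair. Let $\Xi_L(v,v')$ be the product of $j_0$, of $\Theta_j$, of the remaining $\sigma_p$, and of the indicators of $j_0\le B$ and $v'\equiv v\pmod{j_0L}$. It is a periodic function on $L\times L$, and it does not depend on $T$ or $X$.

By \eqref{angle}, $j/T=|d|^{-1/2}xx'X(\vartheta(v')-\vartheta(v))+o(1)$. When $d>0$, differences of angles are taken in $(-\pi,\pi]$. Define a smooth function $\Omega_1$ of compact support in $(0,\infty)^3$ by
\[
\Omega_1(x^2,x'^2,y)=s^{-1}\eta(s)\,\Omega(x,x',s),\qquad s=|d|^{-1/2}xx'y .
\]
We have shown that
\begin{equation}\label{dense}
\Sigma=\frac1T\sum_L\Sigma_L+O(\epsilon TX)+o(X),
\end{equation}
where $L$ runs over the isomorphism classes of lattices and
\[
\Sigma_L=\sum_{v,v'}G(Q(v))\overline{G(Q(v'))}\,\Xi_L(v,v')\,\Omega_1\Bigl(\frac{Q(v)}Y,\frac{Q(v')}Y,X\bigl(\vartheta(v')-\vartheta(v)\bigr)\Bigr).
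\]
Here $v$ and $v'$ are primitive vectors of $C$, and $\vartheta(v)\in I_L$.

\subsection{End of the proof of \eqref{goal}}\label{end}
Constants may now depend on $\Xi_L$ and $\Omega_1$, but not on $T$. We claim that
\begin{equation}\label{claim}
\lim_{T\to\infty}\limsup_{X\to\infty}\frac{|\Sigma_L|}{TY}=0 .
\end{equation}
By the spacing of the angles, there are $O(Y)$ vectors $v$, and $O(T)$ vectors $v'$ for each. By linearity and uniform approximation we may therefore suppose that $\Xi_L$ is the indicator of a product of two cosets. We may also suppose that $\Omega_1(y_1,y_2,y_3)=U_0(y_1)U(y_2)\sigma(y_3)$, with smooth real factors of compact support.

Let $\cA$ be the function of \S\ref{lattices} for the second coset, with $H=\sqrt T$. On an interval of length $H/Y$, the function $\theta\mapsto\sigma(X(\theta-\vartheta(v)))$ varies by $O(H/T)$. So for fixed $v$ the sum over $v'$ equals
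\[
Y\int\sigma\bigl(X(\theta-\vartheta(v))\bigr)\overline{\cA(\theta)}\,d\theta+O(H).
\]
Each $\theta$ is within $O(1/X)$ of at most $O(T)$ of the angles $\vartheta(v)$. Hence
\[
\Sigma_L\ll TY\int_I|\cA(\theta)|\,d\theta+HY
\]
for a bounded interval $I$, and \eqref{claim} follows from Proposition~\ref{sector}.

For $T$ large enough, \eqref{dense} and \eqref{claim} give $\Sigma\ll\epsilon TX$ for all large $X$. By \eqref{unbal}, \eqref{cs} and \eqref{sigma}, $\limsup|S|/X\ll\sqrt\epsilon$, with a constant depending only on $d$, $w$ and $V$. This proves \eqref{goal}.

\subsection{Deduction of the results}\label{deduce}
Theorem~\ref{main} is the case $F=f$, $G=g$. For a polynomial $\alpha n^2+\beta n+\gamma$, write the equation as $(4\alpha a)c=(2\alpha n+\beta)^2+4\alpha\gamma-\beta^2$. The function equal to $f(a'/4\alpha)$ on multiples $a'$ of $4\alpha$, and to $0$ elsewhere, has type $f$. The congruence conditions go into $\Theta$.

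For Theorem~\ref{dickman}, take $F=1_{P^+\le X^{1/u}}$ and $G=1_{P^+\le X^{1/u'}}-\rho(u')$. This replaces the condition on $c$ by the factor $\rho(u')$. Then exchange $a$ and $c$, apply \eqref{goal} with $F=1$, and finish with \eqref{count}. The last assertion follows from Cauchy--Schwarz and the bound $\sum_{n\le X}\tau(n^2+d)^2\ll X(\log X)^3$ \cite{Na}.

By \eqref{count}, Theorem~\ref{main} extends to indicators of Jordan measurable sets with compact closure in $(0,\infty)^2$. For Corollary~\ref{chowla} take $f=g$ and the region $n/2<a\le n$, $\epsilon X\le n\le X$. The range $n<\epsilon X$ contributes at most $\sum_{a\le\epsilon X}R(a)\ll\epsilon X$. The function $\lambda$ satisfies \eqref{np} because $L(1+it,\psi)L(1+it,\psi\chi_K)\ne0$.

In Corollary~\ref{gauss}, for large $X$, two vectors of the disc are consecutive exactly when $v\wedge v'=1$, $\langle v,v'\rangle>0$ and $|v+v'|^2>X$. So the pairs correspond four to one to the triples of $\cV_1$ with $a,c\le X<a+2n+c$. Only $O(\epsilon X)$ pairs have $\min(a,c)\le\epsilon X$, and Theorem~\ref{main} applies to the rest. \qed

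\section{Multiplicative functions in narrow sectors}\label{sectors}

We now prove Proposition~\ref{sector}. Constants may depend on $L$, $\Lambda$, $U$ and $I$.

\subsection{Reduction to Hecke characters}
Identify $L\otimes\Q$ with $K$ so that $L\subset\mathcal O_K$ and $Q$ is a rational multiple $\kappa_0\Nm$ of the norm. We can arrange that, up to an additive constant, $\vartheta(v)$ is $\arg v$ if $d>0$ and $\frac12\log|v/\bar v|$ if $d<0$. Let $q$ be a positive multiple of $4d$ and of the numerator and denominator of $\kappa_0$, such that $L$ and $\Lambda$ are unions of cosets of $q\mathcal O_K$. An integral ideal is \emph{primitive} if it is prime to $q$ and is divisible by no rational integer greater than $1$. We write $\sum^*$ for sums over primitive ideals.

Factor $(v)=\fb\fa$, where $\fb$ is supported on the primes above $q$ and $\fa$ is prime to $q$. The vectors with $\Nm\fb>B$ contribute $\ll\sum_{\Nm\fb>B}\Nm\fb^{-1}$ to $\int_I|\cA|$. This is the tail of a convergent series, so we may fix $\fb$. Then $Q(v)=b\,\Nm\fa$, for a fixed integer $b$ composed of primes dividing $q$.

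Let $K_1$ be the group of totally positive $x\in K^\times$ with $x\equiv1\bmod q^2$. The condition $v\in C$ and the conditions on $v$ at the primes above $q$ describe finitely many cosets of $K_1$. Fix one. Its primitive vectors, modulo the units in $K_1$, correspond bijectively to the primitive ideals $\fa$ in one narrow ray class modulo $q^2$.

The angle induces a homomorphism from $\{(x):x\in K_1\}$ to a circle $\R/\varpi\Z$. Extend $e(\vartheta/\varpi)$ to a unitary Hecke character $\xi$ of the ideals prime to $q$. Detect the ray class with its characters $\chi$, and absorb $b$ into $U$. The part of $\cA$ that comes from our coset has period $\varpi$. Its $k$-th Fourier coefficient is $\ll\min(1,Y/(H|k|))\max_\chi|D(k)|$, up to replacing $k$ by $-k$, where
\[
D(k)=\frac1Y\sideset{}{^*}\sum_\fa G(\Nm\fa)\,\chi\xi^k(\fa)\,U\Bigl(\frac{\Nm\fa}Y\Bigr).
\]

\subsection{Preliminary estimates}
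For coefficients $\beta_\fa$ on the ideals prime to $q$ of norm at most $y$,
\begin{equation}\label{ls}
\sum_{|k|\le M}\Bigl|\sum_\fa\beta_\fa\xi^k(\fa)\Bigr|^2\ll(M+y)\sideset{}{^*}\sum_\fa\Bigl(\sum_{n\ge1}|\beta_{n\fa}|\Bigr)^2 .
\end{equation}
To see this, write each ideal as $n\fa$ with $\fa$ primitive. Fix the ray class of $\fa$ and the class of $n$ modulo $q^2$. The latter fixes $\xi((n))$. If $\fa\ne\fa'$ are primitive and in the same ray class, then $\fa\overline{\fa'}=(\alpha)$ with $\alpha\in\Q_{>0}K_1$ and $\Nm\alpha\le y^2$. No such $\alpha$ is rational, so $|\alpha-\bar\alpha|\ge1$. Hence $|\xi(\fa)-\xi(\fa')|\gg1/y$, and \eqref{ls} is the large sieve inequality.

We quote two facts about Hecke $L$-functions. The first is a subconvex bound $L(\frac12+it,\xi^k)\ll(|k|+|t|)^{1/2-\delta}$ for $k\ne0$, with some $\delta>0$ \cite{So,MV}. For $1\le|k|\le2Y$ it gives
\begin{equation}\label{sub}
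\sum_\fa\xi^k(\fa)e^{-\Nm\fa/y}\ll y^{1/2}Y^{1/2-\delta}.
\end{equation}
The second is Coleman's zero-free region \cite{Co}. For $k\ne0$, the function $L(\sigma+it,\chi\xi^k)$ has no zero with $\sigma>1-c(\log V)^{-2/3}(\log\log V)^{-1/3}$, where $V=|k|+|t|+10$. By the usual contour shift, for $1\le|k|\le2Y$,
\begin{equation}\label{pnt}
\sum_{\Nm\fp\le y}\chi\xi^k(\fp)\ll y\exp\bigl(-(\log Y)^{1/5}\bigr),\qquad\exp\bigl((\log Y)^{0.89}\bigr)\le y\le Y .
\end{equation}
Here and below $\fp$ denotes a split prime ideal not dividing $q$.

By \eqref{ls} and dyadic summation, the frequencies $|k|>Y/\sqrt H$ contribute $O(1/H)$ to the mean square of $\cA$. By Parseval's identity it remains to treat $k=0$ and $1\le|k|\le Y/\sqrt H$.

\subsection{The zero frequency}
Let $r_k(m)=\sum^*_{\Nm\fa=m}\chi\xi^k(\fa)$. This function is multiplicative, and $|r_k(p^e)|\le2$.

In case (a), $D(0)=o(1)$ follows from \eqref{halasz} applied to $gr_0$, unless
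\[
\sum_\fp\frac{1-\Re g(\Nm\fp)\chi(\fp)\Nm\fp^{-it}}{\Nm\fp}<\infty
\]
for some $t$. In that case $\sum_\fp|\chi(\fp)-\chi(\bar\fp)|^2/\Nm\fp<\infty$, so $\chi$ is invariant under conjugation. By Hilbert's Theorem 90 for id\`ele classes, $\chi=\psi\circ\Nm$ for a Dirichlet character $\psi$. This contradicts \eqref{np}.

In case (b), imposing primitivity only at the primes $p\le z$ costs $O(1/z)$. By inclusion-exclusion we may then sum over all ideals prime to $q$, with a dilate of $U$. The smoothness condition is detected by $\sum_{\fd\mid\fa}\mu(\fd)$, where $\fd$ is composed of prime ideals of norm above $X^{1/u}$. We have $\sum_\fm\chi(\fm)U(\Nm\fm/y)=c_\chi y+O(y^{1/2})$, with $c_\chi=0$ unless $\chi$ is principal.

There are $O_u(x/\log X)$ such ideals $\fd\ne(1)$ of norm at most $x$, so the error terms add up to $o(Y)$. For the main term, the prime ideal theorem gives
\[
\sum_{\Nm\fd\ll Y}\frac{\mu(\fd)}{\Nm\fd}\longrightarrow\sum_{l\ge0}\frac{(-1)^l}{l!}\int_{\substack{t_1,\dots,t_l\ge1\\ t_1+\dots+t_l\le u}}\frac{dt_1\cdots dt_l}{t_1\cdots t_l}=\rho(u).
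\]
So $D(0)=o(1)$ in this case too.

\subsection{The other frequencies}
In case (b), $G$ is a linear combination of two multiplicative functions. So the next lemma completes the proof of Proposition~\ref{sector}.

\begin{lemma}
Uniformly over multiplicative functions $G$ with $|G|\le1$,
\[
\lim_{H\to\infty}\limsup_{Y\to\infty}\sum_{1\le|k|\le Y/\sqrt H}|D(k)|^2=0 .
\]
\end{lemma}

\begin{proof}
\emph{Ranges of primes.} Let $J_0$ be large, and let $J$ be the largest integer with $(J!)^6\le\sqrt{\log Y}$. For $J_0\le j\le J$ put $L_j=(j!)^6$, and let $\cI_j$ be the set of powers $P=2^l$ with $L_j\le l<j^2L_j$. Put $L_{J+1}=(\log Y)^{0.9}$, and define $\cI_{J+1}$ by $L_{J+1}\le l<(\log Y)^{0.91}$. We say that $\fp$ is in range $j$ if $P<\Nm\fp\le2P$ for some $P\in\cI_j$. The ranges are disjoint, and $(\log Y)^{0.4}\le\log P\le(\log Y)^{0.6}$ on $\cI_J$.

By \eqref{HT}, the primitive ideals of norm $O(Y)$ that miss some range number $\ll Y/J_0+o(Y)$. By \eqref{ls} they contribute $O(1/J_0)+o(1)$. We remove them from $D(k)$.

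\emph{Factorization.} Let $\omega_j(\fm)$ count the distinct prime divisors of $\fm$ in range $j$. Put $\beta_j(\fm)=G(\Nm\fm)/(1+\omega_j(\fm))$ if $\fm$ is primitive and meets every other range, and $\beta_j(\fm)=0$ otherwise. On primitive ideals, $\beta_j$ depends only on the norm. Ramar\'e's identity gives
\[
D(k)=\frac1Y\sum_{\fp\text{ in range }j}\ \sum_\fm G(\Nm\fp)\beta_j(\fm)\,\chi\xi^k(\fp\fm)\,U\Bigl(\frac{\Nm\fp\fm}Y\Bigr)+E_j(k).
\]
The coefficients of $E_j$ are $O(1/Y)$. They are supported on primitive multiples of some $\fp^2$, and on ideals $p\fa$ with $\fa$ primitive and $p=\Nm\fp$, where $\fp$ is in range $j$. Let $U$ be supported in $(0,C_0]$ with $C_0\ge1$. For given $\fa$, the number of such $p$ is $\ll\sqrt x/\log x$ with $x=C_0Y/\Nm\fa$, and it is zero unless $x\ge4^{L_j}$. So \eqref{ls} gives $\sum_{|k|\le Y}|E_j(k)|^2\ll1/L_j$.

Write $U(x)=\int\widetilde U(t)x^{it}dt$, and let $\nu$ be the probability measure proportional to $|\widetilde U(t)|dt$. For $P\in\cI_j$, let $A_P(k)$ and $B_P(k)$ be the $L^2(\nu)$-norms in $t$ of
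\[
\frac1P\sum_{P<\Nm\fp\le2P}G(\Nm\fp)\chi\xi^k(\fp)\Nm\fp^{it}\quad\text{and}\quad\frac PY\sum_{\Nm\fm\le C_0Y/P}\beta_j(\fm)\chi\xi^k(\fm)\Nm\fm^{it}.
\]
Then for every $j$,
\begin{equation}\label{ramare}
|D(k)|\ll\sum_{P\in\cI_j}A_P(k)B_P(k)+|E_j(k)| .
\end{equation}

\emph{High moments.} For $P$ and $P_1$ in any of the sets $\cI_j$ we have
\begin{equation}\label{moments}
\begin{aligned}
\sum_{|k|\le Y}A_{P_1}(k)^{2\ell}B_P(k)^2&\ll(2\ell)^{2\ell}&&\text{if }P_1^\ell\ge P,\\
\sum_{|k|\le Y}A_{P_1}(k)^{2\ell}&\ll(2\ell)^{2\ell}&&\text{if }P_1^\ell\ge Y.
\end{aligned}
\end{equation}
Consider the first bound. By Jensen's inequality we may fix the two values of $t$. Put $y=P_1^\ell Y/P\ge Y$. The product of the polynomials is supported on norms at most $C_02^\ell y$. Its coefficient at $\fa$ is at most $\ell!\,\tau'(\fa)/y$, where $\tau'$ counts the divisors composed of primes of norm in $(P_1,2P_1]$. In \eqref{ls} only integers $n$ composed of such primes occur. We have $\tau'(n\fa)\le\tau(n)^2\tau'(\fa)$, $\sum_n\tau(n)^2/n\ll1$ and $\sum_{\Nm\fa\le x}\tau'(\fa)^2\ll x$. So \eqref{ls} and Minkowski's inequality give $O(\ell!^2\,4^\ell)$. The second bound is the same with $y=P_1^\ell$.

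\emph{Sorting the frequencies.} Put $\alpha=\delta/3$ and $\alpha_j=\alpha(1-1/j)$. Place $k$ in $\cK_j$ if $j\le J$ is the first index such that $A_P(k)\le P^{-\alpha_j}$ for all $P\in\cI_j$. Place $k$ in $\cK_{J+1}$ if there is no such index. On $\cK_j$ we use \eqref{ramare} with that $j$.

For $j=J_0$, take $\sqrt H$ larger than every $P\in\cI_{J_0}$. Then $\sum_{|k|\le Y/\sqrt H}B_P^2\ll1$ by \eqref{ls}, and so $\sum_{\cK_{J_0}}A_P^2B_P^2\ll P^{-\alpha}$.

For $J_0<j\le J$, each $k\in\cK_j$ has $A_{P_1}(k)>P_1^{-\alpha_{j-1}}$ for some $P_1\in\cI_{j-1}$. With $\ell=\lceil\log P/\log P_1\rceil$, the bound \eqref{moments} gives
\[
\sum_{\cK_j}A_P^2B_P^2\ll P^{-2\alpha_j}\sum_{P_1}P_1^{2\ell\alpha_{j-1}}(2\ell)^{2\ell}\le P^{-2\alpha/j^2}\sum_{P_1}P_1^{2\alpha}(2\ell)^{2\ell}.
\]
Here $\log P_1\le j^{-4}\log P$ and $\ell\log2\ell\ll(j\log j)L_{j-1}^{-1}\log P$. So the right side is $\ll P^{-\alpha/j^2}$ when $J_0$ is large. By Minkowski's inequality in $P$, the sets $\cK_{J_0},\dots,\cK_J$ together contribute $O(1/J_0)$ to $\sum|D(k)|^2$.

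\emph{The exceptional frequencies.} The second bound of \eqref{moments}, used on $\cI_J$, gives $|\cK_{J+1}|\le Y^{2\alpha+o(1)}$. We use the Hal\'asz--Montgomery inequality
\[
\sum_{k\in\cK}\Bigl|\sum_\fa\beta_\fa\xi^k(\fa)\Bigr|^2\le\sum_\fa|\beta_\fa|^2\cdot\max_{k\in\cK}\sum_{k'\in\cK}\Bigl|\sum_\fa\gamma_\fa\xi^{k-k'}(\fa)\Bigr|,
\]
valid when $\gamma\ge0$ and $\gamma\ge1$ on the support of $\beta$.

Let $P\in\cI_{J+1}$. Take $\gamma_\fa=e^{1-\Nm\fa/y}$ with $y=C_0Y/P=Y^{1-o(1)}$. Then \eqref{sub} gives $\sum_{\cK_{J+1}}B_P^2\ll1$. So the $k$ with $A_P(k)\le(\log Y)^{-2}$ contribute $O((\log Y)^{-4})$ to $\sum_{\cK_{J+1}}A_P^2B_P^2$.

By \eqref{moments} with $\ell\ll(\log Y)^{0.1}$, the other $k$ form a set $\cK'$ of size at most $\exp((\log Y)^{0.11})$. Take for $\gamma$ the indicator of the primes of norm in $(P,2P]$. Then \eqref{pnt} gives $\sum_{\cK'}A_P^2\ll(\log P)^{-2}$.

Finally we bound $B_P(k)$ pointwise for $k\ne0$. Since $\beta_j$ depends only on the norm, $B_P(k)\le(P/Y)\sum_{m\le C_0Y/P}|r_k(m)|$. The character $\fa\mapsto\chi\xi^k(\fa/\bar\fa)$ has the form $\chi'\xi^{2k}$. So for $p=\fp\bar\fp$,
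\[
|r_k(p)|=|1+\chi'\xi^{2k}(\fp)|\le2-\tfrac12\bigl(1-\Re\chi'\xi^{2k}(\fp)\bigr).
\]
Apply \eqref{pnt} to the primes $p>\exp((\log Y)^{0.9})$, and then \eqref{HT}. This gives $B_P(k)\ll(\log Y)^{-1/40}$. Altogether
\[
\Bigl(\sum_{\cK_{J+1}}|D(k)|^2\Bigr)^{1/2}\ll\sum_{P\in\cI_{J+1}}\Bigl(\frac1{(\log Y)^2}+\frac{(\log Y)^{-1/40}}{\log P}\Bigr)+o(1)=o(1).
\]
Since $J_0$ is arbitrary, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bl} V. Blomer, \emph{Sums of Hecke eigenvalues over values of quadratic polynomials}, Int. Math. Res. Not. (2008), rnn059.
\bibitem{BFMW} J. Bober, D. Fretwell, G. Martin and T. D. Wooley, \emph{Smooth values of polynomials}, J. Aust. Math. Soc. 108 (2020).
\bibitem{Co} M. D. Coleman, \emph{A zero-free region for the Hecke $L$-functions}, Mathematika 37 (1990).
\bibitem{Da} C. Dartyge, \emph{Entiers de la forme $n^2+1$ sans grand facteur premier}, Acta Math. Hungar. 72 (1996).
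\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. 141 (1995).
\bibitem{GMPP} L. Grimmelt, J. Merikoski, M. Pandey and A. Pascadi, \emph{Primes and the M\"obius function over quadratic polynomials}, arXiv:2610.41356.
\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.
\bibitem{Ha} G. Harman, \emph{On values of $n^2+1$ free of large prime factors}, Arch. Math. 90 (2008).
\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, preprint, 2021.
\bibitem{Ho} C. Hooley, \emph{On the number of divisors of a quadratic polynomial}, Acta Math. 110 (1963).
\bibitem{IKW} K.-H. Indlekofer, I. K\'atai and R. Wagner, \emph{A comparative result for multiplicative functions}, Lithuanian Math. J. 41 (2001).
\bibitem{JT} O. J\"arviniemi and J. Ter\"av\"ainen, \emph{Gaussian almost primes in almost all narrow sectors}, Rev. Mat. Iberoam. 40 (2024).
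\bibitem{Kl} O. Klurman, \emph{Correlations of multiplicative functions and applications}, Compos. Math. 153 (2017).
\bibitem{Ku} J. Ku\'s, \emph{Hal\'asz theorems for Gaussian ideals in sectors and short intervals}, arXiv:2605.19105.
\bibitem{MT} H. Maier and G. Tenenbaum, \emph{On the set of divisors of an integer}, Invent. Math. 76 (1984).
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015).
\bibitem{MV} Ph. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Na} M. Nair, \emph{Multiplicative functions of polynomial values in short intervals}, Acta Arith. 62 (1992).
\bibitem{O1} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, 2026.
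\bibitem{O2} OpenAI, \emph{The joint Dickman law for consecutive integers}, preprint, 2026.
\bibitem{So} P. S\"ohne, \emph{On an upper bound for Hecke zeta-functions with Groessencharacters}, J. Number Theory 66 (1997).
\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem{Te} N. Templier, \emph{A non-split sum of coefficients of modular forms}, Duke Math. J. 157 (2011).
\bibitem{TT} N. Templier and J. Tsimerman, \emph{Non-split sums of coefficients of $GL(2)$-automorphic forms}, Israel J. Math. 195 (2013).
\bibitem{Ter} J. Ter\"av\"ainen, \emph{On the Liouville function at polynomial arguments}, Amer. J. Math. 146 (2024).
\bibitem{To} \'A. T\'oth, \emph{Roots of quadratic congruences}, Int. Math. Res. Not. (2000), no.~14.
\end{thebibliography}
\end{document}
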